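\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Light rays and a question of Ma\~n\'e]{On light rays without conjugate points and a question of Ma\~n\'e}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed surface every regular energy level below Ma\~n\'e's critical value of the universal cover has conjugate points. This answers, in dimension two, a question going back to Ma\~n\'e; the conclusion was known for almost every level. The result covers Tonelli Lagrangians as well as non-exact magnetic flows. We lift the orbits to light rays in a three-dimensional spacetime and show that, in the absence of conjugate points, every light ray lies on an entire null graph. In higher dimensions we prove the magnetic statement with focal points in place of conjugate points.
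\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the relation between conjugate points and Ma\~n\'e's critical value. Let $M$ be a closed connected manifold with universal cover $\tM$. Let $L:TM\to\R$ be a smooth Tonelli Lagrangian, that is, fiberwise superlinear with positive definite Hessian, and let $h:T^*M\to\R$ be its Hamiltonian. Lifts to $\tM$ are denoted by the same letters. The action of a curve at energy $k$ is $A_k=\int (L+k)\,ds$, and we set
\begin{equation}\label{cu}
c_u=\inf\{k: A_k\geq 0 \text{ on all closed curves in }\tM\},\qquad e_0=\max_x\min_p h(x,p).
\end{equation}
The level $h^{-1}(k)$ \emph{has conjugate points} if, at one of its points and for some nonzero time, the differential of the Hamiltonian flow takes a nonzero vertical vector to a vertical vector.

Ma\~n\'e asked whether every level below the critical value of the Abelian cover has conjugate points. G.~and M.~Paternain \cite{PP97} gave counterexamples with $k\geq c_u$, and this left the following question, recorded as open in \cite[Sec.~1.3]{Con06}:
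\begin{center}
\emph{Does every energy level $k<c_u$ have conjugate points?}
\end{center}
The answer is yes for nonempty regular levels below $e_0$ \cite[Cor.~1.13]{CI99}, and $e_0$ itself is not a regular value. In the remaining range, Contreras \cite{Con06} obtained conjugate points for an open set of energies of full measure, and for those levels at which the action satisfies the Palais--Smale condition. It is also known that no level below $c_u$ is Anosov \cite{CIPP98,BP02}. Our main result removes the exceptional set of energies on surfaces.

\begin{theorem}\label{thm:mane}
Let $M$ be a closed surface and suppose that $h^{-1}(k)$, $k>e_0$, has no conjugate points. Then every orbit of energy $k$ in $T^*\tM$ lies in the graph of $du$ for some $u\in C^{1,1}_{\rm loc}(\tM)$ with $h(x,du)=k$. Every segment of such an orbit minimizes $A_k$ among curves in $\tM$ with the same endpoints, and $k\geq c_u$.

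In particular, every nonempty regular level below $c_u$ has conjugate points.
\end{theorem}

A Riemannian metric $g$ and a closed 2-form $\Omega$ define magnetic geodesics by $D_s\dot x=F(\dot x)$, where $g(Fv,w)=\Omega(v,w)$. Wherever $\Omega=d\omega$, these are the orbits of $L=\frac12|v|^2-\omega(v)$. Formula \eqref{cu} still defines $c_u\in[0,\infty]$ if $\Omega$ is exact on $\tM$, and otherwise we put $c_u=\infty$. After rescaling $\Omega$ it is enough to consider unit speed, $k=\frac12$. By a Jacobi field we then mean the variation field $J$ of a family of unit speed magnetic geodesics. As in \cite{AMT}, two points are conjugate if the normal component $J^\perp$ of some Jacobi field vanishes at both without vanishing identically. We write $\ell$ for length. The magnetic version of our result requires no compactness, completeness or convexity.

\begin{theorem}\label{thm:mag}
Let $D$ be a simply connected surface with a metric $g$ and a magnetic field $d\omega$. Suppose that unit speed magnetic geodesics in $D$ have no conjugate points. Then each of their segments minimizes $\ell(c)-\int_c\omega$ among curves $c$ with the same endpoints, and
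\[
\Big|\int_c\omega\Big|<\ell(c)\quad\text{for every nonconstant closed curve } c.
\]
In particular, a magnetic flow on a closed surface has conjugate points at every energy $0<k<c_u$.
\end{theorem}

The range is sharp, because the horocycle flow has no conjugate points and has energy $c_u$. For recent work on magnetic surfaces without conjugate points see \cite{GR26}, where the energy is assumed to be above the critical value. Riemannian surfaces with non-convex boundary and no conjugate points are studied in \cite{GMT21}.

The usual proof of the Cartan--Hadamard theorem does not apply to these flows. The exponential map is a local diffeomorphism, but the action does not control the length of an orbit, so the lift of a short path may run off to infinity. The Palais--Smale condition can fail for the same reason. We do not exclude this behavior. Instead we continue the family of orbits past the place where it stops.

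We carry this out on a lift of the flow, which in the magnetic case is described by the relation
\begin{equation}\label{XG}
X=(1-\omega)\pt_t+G
\end{equation}
between the magnetic vector field $G$ and the null geodesic vector field $X$ of
\begin{equation}\label{gbar}
\overline g=-(dt+\omega)^2+g.
\end{equation}
The correspondence between the two families of curves is classical, see e.g. \cite{GHWW09}. Oksanen, Paternain and Sarkkinen \cite{OPS} used it in the form \eqref{XG} to invert the light ray transform by means of the magnetic X-ray transform. In the lift, a solution of the Hamilton--Jacobi equation becomes a null surface, and a null surface in three dimensions is swept out by a one-parameter family of light rays. It can therefore be prolonged by solving an ordinary differential inclusion. Once the problem is lifted, stationarity is no longer needed.

\begin{theorem}\label{thm:lor}
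Let $D$ be a simply connected surface and let $\overline g$ be given by \eqref{gbar} on $\R\times D$. Here $g$ and $\omega$ may depend on $t$, and are bounded over compact subsets of $D$ uniformly in $t$. If no null geodesic has conjugate points, then every null geodesic lies in an achronal null surface $\{t=u(x)\}$ with $u\in C^{1,1}_{\rm loc}(D)$, and there are no closed timelike curves.
\end{theorem}

We do not answer Ma\~n\'e's question when $\dim M\geq3$. Subsection \ref{subs:higher} shows that Theorem \ref{thm:mag} is false for three-dimensional $D$, and proves a weaker result for closed manifolds of any dimension.

\subsection{Applications}

\subsubsection{Locating conjugate points}
Theorem \ref{thm:mag} applies to any open disk in a surface. Hence, if the magnetic flux through a smoothly embedded closed disk is at least its perimeter, then every neighborhood of the disk contains a unit speed magnetic geodesic segment with conjugate points. In the stationary spacetime \eqref{gbar}, this says that light rays must focus above any open disk over which there is a closed timelike curve.

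\subsubsection{Horocycle flows}
Let $M$ be a closed oriented surface with $\Omega=b\,dA$ and Gaussian curvature $K_g$. Let $m$ be the Liouville probability measure on $SM$, and let $\gamma_v$ be a lift to $\tM$ of the magnetic geodesic with initial velocity $v$. The mean escape rate
\[
\Lambda=\lim_{s\to\infty}\frac1s\int_{SM}d(\gamma_v(0),\gamma_v(s))\,dm(v)
\]
exists by subadditivity.

\begin{theorem}\label{thm:horo}
Suppose that $\chi(M)<0$ and that the unit speed magnetic flow has no conjugate points. Then $\Lambda>0$, unless $b$ is constant and $K_g=-b^2$, in which case the flow is the horocycle flow.
\end{theorem}

Section 2 describes the lift. In Section 3 we study Jacobi fields and construct a null strip around each light ray. Section 4 prolongs these strips to entire graphs and proves Theorems \ref{thm:mane}--\ref{thm:lor}. Section 5 discusses higher dimensions and proves Theorem \ref{thm:horo}. Three classical results used along the way are stated in the Appendix.

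\section{From magnetic geodesics to null geodesics}\label{sec:lift}

Let $D$ be a connected manifold without boundary. We equip $\R\times T^*D$ with coordinates $(t,x,p)$ and the contact form $\alpha=dt-p\,dx$. Let $H(t,x,p)$ be a smooth function such that
\begin{itemize}
\item[(H1)] each $H(t,x,\cdot)$ has positive definite Hessian and takes a negative value;
\item[(H2)] over each compact subset of $D$, the covectors $p$ with $H(t,x,p)\leq0$ are bounded uniformly in $t$.
\end{itemize}
Then $\Sigma=H^{-1}(0)$ is a sphere bundle over $\R\times D$, and the tangent vector $H_p\in T_xD$ does not vanish on $\Sigma$. Let $\pi:\Sigma\to D$ be the projection. The characteristic vector field
\begin{equation}\label{Xfield}
X=p(H_p)\,\pt_t+H_p\cdot\pt_x-(H_x+H_t\,p)\cdot\pt_p
\end{equation}
satisfies $XH=0$, $\alpha(X)=0$ and $d\alpha(X,\cdot)=dH-H_t\alpha$. So $X$ is tangent to $\Sigma$, where $\mathcal L_X\alpha=-H_t\alpha$.

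We multiply $X$ by a positive function, if necessary, to make it complete on $\Sigma$. We keep the name $X$ and denote its flow by $\phi_s$. Since $\alpha(X)=0$, this flow still preserves the distribution
\[
\cE=T\Sigma\cap\ker\alpha .
\]
We have two examples in mind.

\emph{Light rays.} For the metric \eqref{gbar} take
\begin{equation}\label{Hlor}
H=\tfrac12\,\overline g^{-1}(-dt+p,-dt+p)=\tfrac12\big(|p+\omega|_g^2-1\big).
\end{equation}
Then \eqref{Xfield} is the null bicharacteristic field, with covectors normalized to have $dt$-component $-1$. Its orbits project to the null geodesics. The velocity $v=H_p=(p+\omega)^\sharp$ has unit length and $\dot t=1-\omega(v)$. If $g$ and $\omega$ do not depend on $t$, then $\Sigma=\R\times SD$ and \eqref{Xfield} is exactly \eqref{XG}. Vectors in $\cE$ correspond to variations through null geodesics whose variation field is orthogonal to the geodesic.

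\emph{Tonelli Hamiltonians.} For $k>e_0$ take $D=\tM$ and $H=h-k$. Then $\Sigma=\R\times h^{-1}(k)$ and $X=(L+k)\pt_t+G$, where $G$ is the Hamiltonian vector field of $h$.

Whenever $H$ is independent of $t$, forgetting the $\pt_t$-component identifies $\cE$ with the tangent space of the energy level, and identifies the two linearized flows.

\section{Jacobi fields and null surfaces}

In this section and the next, $D$ is a simply connected surface and $H$ satisfies (H1) and (H2). We fix an area form $\mu$ on $D$, and auxiliary complete Riemannian metrics on $D$ and $\Sigma$.

The distribution $\cE$ has rank three. The kernel of $d\pi:\cE\to TD$ is the line $\cV$ tangent to the fibers of $\Sigma\to\R\times D$. For $\zeta\in\cE_z$ put
\[
y_\zeta(s)=\mu\big(H_p(\phi_sz),\,d\pi\,d\phi_s\zeta\big).
\]
Up to a nonvanishing factor, this is the normal component of the Jacobi field defined by $\zeta$. It vanishes exactly when $d\phi_s\zeta\in\R X\oplus\cV$. Let
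\[
\cC=\{\zeta\in\cE: y_\zeta(s)\geq0\text{ for all }s\in\R\}.
\]
This is a closed, $d\phi_s$-invariant subset of $\cE$ whose fibers are convex cones containing $\R X$. In the classical setting it is the region between the two Green bundles. Those bundles need not be continuous, and the closedness of $\cC$ is what we use in place of continuity.

\begin{lemma}\label{cone-lemma}
If $\zeta\in\cE\setminus\R X$, then all zeros of $y_\zeta$ are simple. Consequently $y_\zeta>0$ on $\R$ for $\zeta\in\cC\setminus\R X$. Moreover, over each compact subset of $\Sigma$ there is a constant $C$ such that $|\zeta|\leq C|d\pi\zeta|$ for all $\zeta\in\cC$.
\end{lemma}

\begin{proof}
We may assume that the zero is at $s=0$ and, as $y_X\equiv0$, that $\zeta\in\cV\setminus\{0\}$. Regard $\zeta$ as a covector on $D$, so that $\zeta(H_p)=0$. By \eqref{Xfield}, $\dot y_\zeta(0)$ is a positive multiple of $\mu(H_p,H_{pp}\zeta)$. This is nonzero, because $\zeta(H_{pp}\zeta)>0$ shows that $H_{pp}\zeta$ is not a multiple of $H_p$.

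A nonnegative function on $\R$ has no simple zeros, which gives the second claim. In particular $\cC\cap\cV=\{0\}$. The last claim follows since the unit vectors of $\cC$ over a compact set form a compact set.
\end{proof}

\begin{definition}
We say that $H$ is \emph{disconjugate} if $\cC_z\neq\R X$ for every $z\in\Sigma$.
\end{definition}

\begin{lemma}\label{disc-lemma}
Under the hypotheses of Theorem \ref{thm:mane}, \ref{thm:mag} or \ref{thm:lor}, the corresponding function $H$ of Section \ref{sec:lift} is disconjugate.
\end{lemma}

\begin{proof}
For Theorem \ref{thm:mane} we use the Green bundles of \cite[Prop.~A]{CI99}: along an orbit without conjugate points in a regular level of a Tonelli Hamiltonian, there is an invariant Lagrangian subbundle that is tangent to the level, contains $G$, and is transverse to the vertical. A vector of this subbundle that is independent of $G$ gives $\zeta\in\cE$ for which $y_\zeta$ has no zeros. So $\zeta$ or $-\zeta$ lies in $\cC\setminus\R X$.

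In the other two cases the hypothesis says that $y_\zeta$ has at most one zero when $\zeta\notin\R X$. Since $\cE_z/\R X$ is two-dimensional, for each $j\in\mathbb N$ there is a unit vector $\zeta_j\in\cE_z$ orthogonal to $X$ with $y_{\zeta_j}(-j)=0$. Choose its sign so that $y_{\zeta_j}>0$ on $(-j,\infty)$. Any limit point of $(\zeta_j)$ lies in $\cC_z\setminus\R X$.
\end{proof}

We call a Lipschitz curve $z(r)$ in $\Sigma$ \emph{admissible} if $c=\pi\circ z$ is smooth, $\mu(H_p(z),\dot c)>0$ everywhere, and $\dot z\in\cC$ almost everywhere.

\begin{lemma}\label{lift-lemma}
Let $H$ be disconjugate and $z_0\in\Sigma$. Let $c$ be a smooth curve in $D$ with $c(0)=\pi(z_0)$ and $\mu(H_p(z_0),\dot c(0))>0$. Then near $r=0$ the curve $c$ has an admissible lift with $z(0)=z_0$.
\end{lemma}

\begin{proof}
Take coordinates $(x,q)$ near $z_0=(c(0),q_0)$ in which $\pi(x,q)=x$, and set
\[
Q(r,q)=\{w\in\R^2:(\dot c(r),w)\in\cC_{(c(r),q)}\}.
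\]
By disconjugacy, $d\pi(\cC_z)$ is the whole half-plane $\{\mu(H_p(z),\cdot)\geq0\}$. Hence $Q(r,q)$ is nonempty near $(0,q_0)$. These sets are convex, they are uniformly bounded by Lemma \ref{cone-lemma}, and $Q$ has closed graph because $\cC$ is closed. By (A1) in the Appendix, $\dot q\in Q(r,q)$ has a Lipschitz solution near $r=0$ with $q(0)=q_0$.
\end{proof}

We now define the null surfaces that we work with. They are allowed to cover parts of $D$ several times, so we never have to check that two light rays have disjoint projections.

\begin{definition}
A \emph{sheet} is a connected, simply connected smooth surface $N$ without boundary, together with a locally Lipschitz map $\iota:N\to\Sigma$, such that
\begin{itemize}
\item[(S1)] $f=\pi\circ\iota:N\to D$ is a local diffeomorphism;
\item[(S2)] there is a continuous flow $\varphi_s$ on $N$, defined for all $s\in\R$, with $\iota\circ\varphi_s=\phi_s\circ\iota$;
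\item[(S3)] $\iota^*\alpha=0$ almost everywhere.
\end{itemize}
\end{definition}

The flow $\varphi_s$ is generated by the vector field $V=(df)^{-1}d\pi X(\iota)$, which is locally Lipschitz and has no zeros. Thus $N$ is not a sphere, and so it is a plane. Write $\iota=(u,f,p)$. By (S3), $du=p\circ df$ almost everywhere. The right hand side is locally Lipschitz, so
\begin{equation}\label{du}
u\in C^{1,1}_{\rm loc}(N)\quad\text{and}\quad du=p\circ df\ \text{ everywhere}.
\end{equation}

\begin{lemma}\label{tangent-lemma}
Let $\tau$ be a smooth curve in a sheet. Wherever the derivative of $\iota\circ\tau$ exists, it belongs to $\cC\cup(-\cC)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the derivative at $r=0$. By \eqref{du}, $\zeta\in\cE$. If $y_\zeta$ has no zeros we are done. Otherwise $d\phi_s\zeta=aX+w$ for some $s,a\in\R$ and $w\in\cV$. Consider the curve $\sigma(r)=\varphi_{s-ar}(\tau(r))$. The derivative of $\iota\circ\sigma$ at $0$ is $w$, and so that of $f\circ\sigma$ is $0$. Near $\sigma(0)$ the map $\iota$ is a Lipschitz function of $f$. Hence $w=0$ and $\zeta\in\R X$.
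\end{proof}

\begin{lemma}\label{strip-lemma}
Let $z:I\to\Sigma$ be admissible, with $I$ an open interval. Then the strip $\R\times I$ with $\iota(s,r)=\phi_s(z(r))$ is a sheet, for the smooth structure pulled back from $D$.
\end{lemma}

\begin{proof}
The map $\iota$ is locally Lipschitz in $(s,r)$. We show that $f=\pi\circ\iota$ is bi-Lipschitz near any point $(s_0,r_0)$. For almost every $r$ near $r_0$, the vector $\dot z(r)$ lies in a fixed compact subset of $\cC\setminus\R X$. By Lemma \ref{cone-lemma} there are $\delta,C>0$ such that, near $(s_0,r_0)$ and for almost every $r$,
\[
\mu(H_p(\iota),\pt_rf)=y_{\dot z(r)}(s)\geq2\delta,\qquad |\pt_rf|\leq C.
\]
Here we use coordinates on $D$ in which $\pt_sf=e_1$ and $\mu(H_p(\iota),\cdot)=dx^2$ at $(s_0,r_0)$. Both $\pt_sf$ and $H_p(\iota)$ are continuous. So, given $\eta>0$, on a small enough rectangle we have $|\pt_sf-e_1|\leq\eta$ and $\pt_rf^2\geq\delta$. The increments between two points of this rectangle satisfy
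\[
|\Delta f^1|\geq(1-\eta)|\Delta s|-C|\Delta r|,\qquad |\Delta f^2|\geq\delta|\Delta r|-\eta|\Delta s|.
\]
For small $\eta$ this gives
\[
|\Delta f^1|+\frac{2C}{\delta}|\Delta f^2|\geq\frac12|\Delta s|+C|\Delta r|,
\]
as claimed.

By invariance of domain, $f$ is a local homeomorphism. With the smooth structure pulled back by $f$, (S1) holds and $\iota$ is locally Lipschitz. Translation in $s$ gives (S2). Finally, $\pt_s\iota=X$ and $\pt_r\iota=d\phi_s\dot z$ lie in $\cE$ almost everywhere. This property survives a bi-Lipschitz change of variables, which gives (S3).
\end{proof}

\section{Main theorem}

We say that a sheet $N'$ \emph{extends} a sheet $N$ if $N$ is an open invariant subset of $N'$ and the two maps to $\Sigma$ agree on $N$. The central step is that a sheet can be extended as long as it is not a graph over all of $D$.

\begin{lemma}\label{ext-lemma}
Let $H$ be disconjugate, and let $N$ be a sheet for which $f:N\to D$ is not a diffeomorphism. Then $N$ has an extension $N'\neq N$.
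\end{lemma}

\begin{proof}
Give $N$ the pullback of the auxiliary metric on $D$. In this proof, geodesics and balls refer to these two metrics. If $N$ were complete, the local isometry $f$ would be a covering of the simply connected surface $D$, hence a diffeomorphism. So some geodesic of $N$ cannot be continued beyond a finite length.

\emph{Step 1: a point on the edge of $N$.} For $n\in N$, let $\rho$ be the supremum of the radii of balls on which $\exp_n$ is defined. As $n$ runs out along the incomplete geodesic, $\rho$ tends to $0$ while $f(n)$ converges in $D$. Fix $n$ so that $\rho$ is smaller than the injectivity and convexity radii of $D$ at $f(n)$. Then $f$ maps $B=\exp_n\{|w|<\rho\}$ isometrically onto a convex ball $B'\subset D$. The domain of $\exp_n$ is open, so some radial geodesic of $B$ does not extend to length $\rho$. We parametrize it as $\tau:[-\rho,0)\to B$. Then
\begin{equation}\label{escape}
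\tau(r)\text{ leaves every compact subset of $N$ as }r\to0.
\end{equation}
On the other hand, $c=f\circ\tau$ extends as a geodesic of $D$ past $c(0)\in\pt B'$.

By \eqref{du} and (H2), $du$ is bounded on $B$. Hence so is $u$, and $\iota(B)$ is relatively compact in $\Sigma$. Applying Lemmas \ref{tangent-lemma} and \ref{cone-lemma} to geodesic segments in the convex set $B$, we see that $\iota$ is Lipschitz on $B$. Therefore $\iota(n')$ has a limit $z_*\in\Sigma$ as $n'\in B$ and $f(n')\to c(0)$.

\emph{Step 2: the light ray through $z_*$ is tangent to $\pt B'$.} Suppose that $d\pi X(z_*)$ points strictly into $B'$; if it points strictly out, reverse the flow in what follows. Let $d$ be the distance to $n$ on $B$. There are $a>0$ and a neighborhood $U$ of $c(0)$ such that $Vd\leq-a$ on $B\cap f^{-1}(U)$. Since $V$ is bounded on $B$, there is $s_0>0$ with the following property: for all $r$ close to $0$, the trajectory $\varphi_s(\tau(r))$, $0\leq s\leq s_0$, stays in $B\cap f^{-1}(U)$. Indeed, it is too short to leave $f^{-1}(U)$, and it cannot leave $B$ because $d$ decreases along it. It ends in the compact set $K=\{d\leq\rho-as_0\}\subset B$. Thus $\tau(r)\in\varphi_{-s_0}(K)$, contrary to \eqref{escape}.

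\emph{Step 3: a strip across the edge.} By Step 2, $\dot c(0)$ is transverse to $H_p(z_*)$. Changing the sign of $\mu$ affects neither sheets nor disconjugacy, so we may assume $\mu(H_p(z_*),\dot c(0))>0$. By Lemma \ref{tangent-lemma}, $z=\iota\circ\tau$ is then admissible on $(-\varepsilon,0)$ for small $\varepsilon$. After shrinking $\varepsilon$, Lemma \ref{lift-lemma} continues it from $z_*$ to an admissible lift of $c$ on $(-\varepsilon,\varepsilon)$. Let $S=\R\times(-\varepsilon,\varepsilon)$ be the sheet given by Lemma \ref{strip-lemma}. Put $S_-=\R\times(-\varepsilon,0)$ and
\[
j:S_-\to N,\qquad j(s,r)=\varphi_s(\tau(r)).
\]
The map $j$ is continuous, and it intertwines the flows and the maps to $\Sigma$. By (S1) it is a local diffeomorphism. It is also injective. Indeed, $N$ is a plane, $V$ has no zeros and $\tau|_{(-\varepsilon,0)}$ is an embedded arc transverse to $V$, so by (A2) no trajectory is closed or meets this arc twice.

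\emph{Step 4: gluing.} Let $N'$ be obtained from $N$ and $S$ by identifying the open sets $S_-$ and $j(S_-)$. To see that $N'$ is Hausdorff, we must check that the graph of $j$ is closed in $S\times N$. Suppose $(s_i,r_i)\in S_-$ converges to $(s,r)\in S$ and $j(s_i,r_i)\to n'\in N$. Then $\tau(r_i)\to\varphi_{-s}(n')$. By \eqref{escape} we have $r<0$, and so $n'=j(s,r)$.

Thus $N'$ is a connected smooth surface. It is the union of two simply connected open sets with connected intersection, so it is simply connected. The maps to $\Sigma$ and the flows on $N$ and $S$ agree on the overlap, and (S1)--(S3) are inherited. Finally, $N'\neq N$ since $N'$ contains the line $\R\times\{0\}$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $D$ be a simply connected surface, and let $H$ satisfy (H1) and (H2) and be disconjugate. Then for every $z_0\in\Sigma$ there is $u\in C^{1,1}_{\rm loc}(D)$ with $H(u,x,du)=0$ such that
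\[
\{(u(x),x,du(x)):x\in D\}
\]
is invariant under $\phi_s$ and contains $z_0$.
\end{theorem}

\begin{proof}
Lemmas \ref{lift-lemma} and \ref{strip-lemma} give a sheet $N_0$ whose image contains $z_0$. By \eqref{du}, it suffices to find an extension of $N_0$ for which $f$ is a diffeomorphism. Suppose there is none.

We define sheets $N_\beta$ for all countable ordinals $\beta$ by transfinite recursion. Let $N_{\beta+1}$ be a proper extension of $N_\beta$, given by Lemma \ref{ext-lemma}. At a countable limit ordinal take the union of the earlier sheets. This is again a sheet: it is a countable increasing union of open sets, any two points and any loop lie in one of them, and (S1)--(S3) pass to the union.

The union $N_*$ of all the $N_\beta$ is likewise a connected, locally Euclidean Hausdorff space, and it has a local homeomorphism to $D$. By (A3) it is second countable. So countably many of the open sets $N_\beta$ cover $N_*$, which means that $N_*=N_\beta$ for some countable $\beta$. This contradicts $N_{\beta+1}\neq N_\beta$.
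\end{proof}

\begin{remark}
Since sheets are planes, the proof shows in particular that $H$ is never disconjugate when $D$ is a sphere.
\end{remark}

By Lemma \ref{disc-lemma}, Theorem \ref{thm:main} applies in each of the three settings of the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:mane}]
Theorem \ref{thm:main} with $H=h-k$ gives the function $u$. By Fenchel's inequality,
\[
L(x,v)+k=L(x,v)+h(x,du)\geq du(v),
\]
with equality along the orbits in the graph of $du$. So every curve from $x$ to $x'$ has $A_k\geq u(x')-u(x)$, and the segments of the given orbit attain this bound. Taking $x=x'$ shows that $k\geq c_u$. The last assertion follows from this and the result for $k<e_0$ quoted in the Introduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mag}]
Apply Theorem \ref{thm:main} to \eqref{Hlor}. Then $W=(du+\omega)^\sharp$ is a locally Lipschitz unit vector field on $D$, and a prescribed unit speed magnetic geodesic is one of its trajectories. For a piecewise $C^1$ curve $c$ from $x$ to $x'$,
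\[
\ell(c)-\int_c\omega=u(x')-u(x)+\int\big(|\dot c|-g(W,\dot c)\big)\,ds.
\]
The last integral is nonnegative, and it vanishes only if $c$ is a reparametrized trajectory of $W$. This proves minimality. By (A2), $W$ has no closed trajectory. Hence $\int_c\omega<\ell(c)$ for nonconstant closed $c$, and we may apply this to both orientations of $c$.

Now let $M$ be a closed surface, and normalize a level without conjugate points to be $k=\frac12$. If $\tM$ is a plane, then $\Omega=d\omega$ on $\tM$. As $\frac12|v|^2+\frac12\geq|v|$, the inequality just proved gives $c_u\leq\frac12$. If $\tM$ is a sphere, its total curvature is positive, and then every level has conjugate points by \cite[Cor.~B]{AMT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lor}]
The boundedness assumption gives (H2) for \eqref{Hlor}. By Theorem \ref{thm:main}, a prescribed null geodesic lies in a graph $\{t=u(x)\}$ on which $|du+\omega|_g=1$. This graph is a null surface. At a point of the graph, a future directed timelike vector $(\dot t,\dot x)$ satisfies
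\[
\dot t-du(\dot x)=\big(\dot t+\omega(\dot x)\big)-(du+\omega)(\dot x)>|\dot x|-|\dot x|=0.
\]
So along a future directed timelike curve, $t-u(x)$ has positive derivative at each of its zeros, and it has at most one zero. The graph is therefore achronal. Such a graph passes through every point, so no timelike curve is closed.
\end{proof}

\section{Higher dimensions and horocycle flows}

\subsection{What remains true in higher dimensions?}\label{subs:higher}

Theorem \ref{thm:mag} fails for three-dimensional $D$. Take the Euclidean metric and $\Omega=dx^1\wedge dx^2$ on the slab $D=\{|x^1+x^3|<\varepsilon\}\subset\R^3$. Along a unit speed magnetic geodesic,
\[
\frac{d}{ds}(x^1+x^3)=a\cos(s+s_0)+b,\qquad a^2+b^2=1,
\]
and this does not vanish identically on any interval. By compactness of the set of parameters $(a,b,s_0)$, the magnetic geodesic segments in $D$ become uniformly short as $\varepsilon\to0$. So for small $\varepsilon$ they have no conjugate points. However, a circle of radius $R$ in the plane $x^1+x^3=0$ encloses the flux $\pi R^2/\sqrt2$, which exceeds its length for large $R$.

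A positive answer to Ma\~n\'e's question in higher dimensions must therefore use some global hypothesis. We can prove it under a stronger condition on Jacobi fields.

\begin{theorem}\label{thm:focal}
Let $(g,\Omega)$ be a magnetic system on a closed manifold $M$ of dimension at least two. Suppose there is a constant $C$ such that every Jacobi field with $J(0)=0$ along a unit speed magnetic geodesic satisfies
\begin{equation}\label{BA}
|J^\perp(r)|\leq C|J^\perp(s)|,\qquad 0\leq r\leq s.
\end{equation}
Then for each $x\in\tM$ the map $\exp_x(sv)=\gamma_v(s)$, $|v|=1$, $s\geq 0$, is a $C^1$ diffeomorphism from $T_x\tM$ onto $\tM$, and $c_u\leq\frac12$.
\end{theorem}

The case $C=1$ is the absence of focal points. Thus every level $0<k<c_u$ has focal points, in any dimension. Nonpositive magnetic sectional curvature implies \eqref{BA} with $C=1$, see the proof of \cite[Prop.~3.2]{AMT}. An earlier theorem of this type, for K\"ahler magnetic fields, is due to Adachi \cite{Ada12}.

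\begin{proof}
The map $\exp_x$ is $C^1$, with the identity as its differential at $0$. Elsewhere, in polar coordinates, its differential takes $(\dot s,w)$, $w\perp v$, to
\[
\xi=\dot s\,\dot\gamma_v(s)+J(s),\qquad J(0)=0,\quad D_sJ(0)=w.
\]
If $J^\perp(s)=0$, then $J^\perp=0$ on $[0,s]$ by \eqref{BA}, and $w=0$. So $\exp_x$ is a local diffeomorphism.

The variation has unit speed, so $g(D_sJ,\dot\gamma_v)=0$ and $\frac{d}{ds}g(J,\dot\gamma_v)=g(J^\perp,F\dot\gamma_v)$. By \eqref{BA}, $|g(J,\dot\gamma_v)(s)|\leq C\|F\|_\infty s\,|J^\perp(s)|$. Since $J^\perp(s)=\xi^\perp$, we obtain
\[
|\dot s|\leq(1+C\|F\|_\infty s)\,|\xi|.
\]
By Gronwall's inequality, a lift of a path of finite length stays in a compact subset of $T_x\tM$. Hence all such paths lift, and $\exp_x$ is a covering. It is therefore a diffeomorphism, and in particular $\Omega=d\omega$ on $\tM$.

Consider now the light cone of $(0,x)$ in the spacetime \eqref{gbar}, parametrized in $\Sigma=\R\times S\tM$ by $(s,v)\mapsto\phi_s(0,x,v)$. It is tangent to $\cE$, because $\{0\}\times S_x\tM$ is tangent to $\cE$ and the flow preserves $\cE$. By what we just proved, its $t$-coordinate is a continuous function $u$ on $\tM$, smooth away from $x$, and tangency to $\cE$ gives $|du+\omega|=1$ there. So $\int_c\omega\leq\ell(c)$ for closed curves that avoid $x$, and by approximation for all closed curves. Thus $c_u\leq\frac12$.
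\end{proof}

\subsection{Proof of Theorem \ref{thm:horo}}

Let $\lambda$ be the Liouville form on $SM$, and let $\psi$ be the connection form. Suppressing pullbacks from $M$, we have $\lambda(G)=1$, $\psi(G)=b$ and $d\psi=-K_g\,dA$. By the Gauss--Bonnet theorem there is a 1-form $\beta$ on $M$ with
\[
b\,dA=\kappa K_g\,dA+d\beta,\qquad \kappa=\frac{1}{2\pi\chi(M)}\int_Mb\,dA.
\]
Put $\theta=\lambda-\beta+\kappa\psi$.

Given $v\in S\tM$, let $W=(du+\omega)^\sharp$ be the unit vector field on $\tM$ through $v$ from the proof of Theorem \ref{thm:mag}. The map $W:\tM\to S\tM$ is Lipschitz with a constant independent of $v$. This follows from Lemmas \ref{tangent-lemma} and \ref{cone-lemma}, because the projection of $\cC$ to $T(S\tM)$ is invariant under deck transformations and $SM$ is compact.

Let $c$ be a closed curve bounding a 2-chain $\sigma$ in $\tM$. We have $\int_{W\circ c}\lambda=\int_c\omega$, and Stokes' theorem for Lipschitz maps gives $\int_{W\circ c}\psi=-\int_\sigma K_g\,dA$. Hence
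\[
\int_{W\circ c}\theta=\int_\sigma\big(b\,dA-d\beta-\kappa K_g\,dA\big)=0.
\]
Take for $c$ the segment $\gamma_v|_{[0,s]}$ followed by a shortest Riemannian geodesic back to $\gamma_v(0)$. This gives
\[
\int_0^s\theta(G)(\dot\gamma_v(r))\,dr\leq C\,d(\gamma_v(0),\gamma_v(s)),
\]
with $C$ independent of $v$ and $s$. Now $\theta(G)=1-\beta(v)+\kappa b$, the term $\beta(v)$ is odd in $v$, and $m$ is invariant. Averaging over $v$ and writing $A$ for the area of $M$, we get
\begin{equation}\label{rate}
C\Lambda\geq1-\frac{\big(\int_Mb\,dA\big)^2}{2\pi|\chi(M)|\,A}.
\end{equation}

We finish as in \cite{Pat06}. The magnetic Hopf inequality \cite[Thm.~A]{AMT} states that, in the absence of conjugate points, $\int_M(K_g+b^2)\,dA\leq0$, with equality only if $K_g-db(iv)+b^2$ vanishes identically on $SM$. Together with the Cauchy--Schwarz inequality it gives
\[
\Big(\int_Mb\,dA\Big)^2\leq A\int_Mb^2\,dA\leq2\pi|\chi(M)|\,A.
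\]
If $\Lambda=0$, then by \eqref{rate} both inequalities are equalities. The first forces $b$ to be constant, and the second then gives $K_g=-b^2$. \qed

\appendix

\section{Three classical results}

\textbf{(A1)} Let $Q$ assign to each point of a neighborhood of $(0,q_0)\in\R\times\R^d$ a nonempty convex subset of a fixed ball in $\R^d$, and suppose that $Q$ has closed graph. Then $\dot q(r)\in Q(r,q(r))$ for almost every $r$, $q(0)=q_0$, has a Lipschitz solution on a neighborhood of $r=0$. Such a map $Q$ is upper semicontinuous with compact convex values, so this is the existence theorem of \cite[Ch.~2, Sec.~1]{AC84}, applied in both time directions.

\textbf{(A2)} A locally Lipschitz vector field without zeros on the plane has no closed trajectory, and no trajectory meets an embedded transverse arc twice. Otherwise a piece of the trajectory, together with a piece of the arc, would bound a compact disk that is invariant in one time direction. By Poincar\'e--Bendixson theory such a disk contains a zero, see \cite[Ch.~VII]{Har64}.

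\textbf{(A3)} A connected, locally Euclidean Hausdorff space that admits a continuous map with discrete fibers to a second countable Hausdorff space is second countable. This is the Poincar\'e--Volterra theorem \cite[Lemma~23.2]{For81}.

\begin{thebibliography}{GHWW09}

\bibitem[Ada12]{Ada12} T. Adachi. A theorem of Hadamard--Cartan type for K\"ahler magnetic fields. \emph{J. Math. Soc. Japan} 64, 2012.

\bibitem[AMT24]{AMT} V. Assenza, J. Marshall Reber and I. Terek. Magnetic flatness and E. Hopf's theorem for magnetic systems. arXiv:2404.17726, 2024.

\bibitem[AC84]{AC84} J.-P. Aubin and A. Cellina. \emph{Differential Inclusions}. Springer, 1984.

\bibitem[BP02]{BP02} K. Burns and G. P. Paternain. Anosov magnetic flows, critical values and topological entropy. \emph{Nonlinearity} 15:281--314, 2002.

\bibitem[Con06]{Con06} G. Contreras. The Palais--Smale condition on contact type energy levels for convex Lagrangian systems. \emph{Calc. Var. Partial Differential Equations} 27:321--395, 2006. arXiv:math/0304238.

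\bibitem[CI99]{CI99} G. Contreras and R. Iturriaga. Convex Hamiltonians without conjugate points. \emph{Ergodic Theory Dynam. Systems} 19:901--952, 1999.

\bibitem[CIPP98]{CIPP98} G. Contreras, R. Iturriaga, G. P. Paternain and M. Paternain. Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values. \emph{Geom. Funct. Anal.} 8:788--809, 1998.

\bibitem[For81]{For81} O. Forster. \emph{Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem[GR26]{GR26} A. J. Garc\'ia and R. O. Ruggiero. An upper bound for the mean Lorentz force of magnetic flows without conjugate points in terms of the geodesic curvature of horocycles. arXiv:2609.28666, 2026.

\bibitem[GHWW09]{GHWW09} G. W. Gibbons, C. A. R. Herdeiro, C. M. Warnick and M. C. Werner. Stationary metrics and optical Zermelo--Randers--Finsler geometry. \emph{Phys. Rev. D} 79:044022, 2009.

\bibitem[GMT21]{GMT21} C. Guillarmou, M. Mazzucchelli and L. Tzou. Boundary and lens rigidity for non-convex manifolds. \emph{Amer. J. Math.} 143, 2021.

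\bibitem[Har64]{Har64} P. Hartman. \emph{Ordinary Differential Equations}. Wiley, 1964.

\bibitem[OPS25]{OPS} L. Oksanen, G. P. Paternain and M. Sarkkinen. On the interplay between the light ray and the magnetic X-ray transforms. arXiv preprint, 2025.

\bibitem[Pat06]{Pat06} G. P. Paternain. Magnetic rigidity of horocycle flows. \emph{Pacific J. Math.} 225, 2006. arXiv:math/0409528.

\bibitem[PP97]{PP97} G. P. Paternain and M. Paternain. Critical values of autonomous Lagrangian systems. \emph{Comment. Math. Helv.} 72:481--499, 1997.

\end{thebibliography}

\end{document}
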